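# The Tensor Square Conjecture for Almost All Self-Conjugate Partitions via Zero-Free Regions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The tensor square conjecture, proved in 2026, provides for each $n\ne2,4,9$ an irreducible representation of $S_n$ whose tensor square contains every irreducible representation. We show that almost every self-conjugate partition has this property. For large $n$ it suffices that the columns of any one height contain at most $n^{3/4}/(\log n)^C$ boxes, and the exponent $3/4$ is optimal. We also prove, for large $n$, the caret conjecture and the analogous statement for the alternating group. The main tool is a zero-free region for Schur functions. It shows that a Kronecker coefficient is positive whenever the longest sides of the three diagrams have product at most $cn^2$, which is optimal up to the constant $c$.

## 1 Introduction and Main Results

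The irreducible complex representations of $S_n$ are indexed by the partitions $\lambda\vdash n$. We use one symbol for a partition, its Young diagram and its representation. A representation *covers* if it contains every irreducible representation of the group. Heide, Saxl, Tiep and Zalesski [HSTZ] showed that the square of the Steinberg representation covers for most simple groups of Lie type, and asked for an analogue for alternating groups. Pak, Panova and Vallejo [PPV] formulated the question for $S_n$.

**Conjecture 1.1 (Tensor Square Conjecture).** For $n\neq2,4,9$ there is $\lambda\vdash n$ such that $\lambda^{\otimes2}$ covers.

Such a $\lambda$ must be self-conjugate. Saxl proposed the staircase $\varrho_m=(m,m-1,\dots,1)$. Two further candidates in [PPV] are the chopped square $(m^{m-1},m-1)$ and the caret
$$\gamma_m=(3m-1,3m-3,\dots,m+1,m,m-1,m-1,\dots,1,1).$$

Luo and Sellke [LS] proved that $\lambda^{\otimes4}$ covers for a suitable $\lambda$ when $n$ is large. Harman and Ryba [HR] proved that $\varrho_m^{\otimes3}$ covers. In 2026 OpenAI proved Saxl's conjecture [OAI1] and Conjecture 1.1 [OAI2]. See [Slo2] for an exposition of the former, where the question for alternating groups is listed as open.

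Covering is expected to be far more common than these existence theorems show. Bessenrodt and Panova conjectured that it holds for the tensor square of every self-conjugate partition that is not a square and has large enough Durfee size [Zha, Conjecture 1.3]. For random shapes, Sellke [Sel] showed that a product of some constant number of them covers. We prove a sufficient condition for squares that almost all self-conjugate partitions satisfy.

**Definition 1.** A *block* of $\lambda$ is the set of all its columns of one given height. Let $b(\lambda)$ be the largest number of boxes in a block, and let $M(\lambda)=\max(\lambda_1,\lambda_1')$.

**Theorem 1.2.** There is an absolute constant $C$ such that, for large $n$, $\lambda^{\otimes2}$ covers for every self-conjugate $\lambda\vdash n$ with
$$b(\lambda)\le n^{3/4}/(\log n)^C.$$
For infinitely many $n$ there is a self-conjugate $\lambda\vdash n$ with $b(\lambda)\le2n^{3/4}$ whose tensor square does not cover.

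**Corollary 1.3.** The proportion of self-conjugate $\lambda\vdash n$ for which $\lambda^{\otimes2}$ covers tends to $1$. Also, $\gamma_m^{\otimes2}$ covers for all large $m$.

**Theorem 1.4.** For all large $n$, the alternating group $A_n$ has an irreducible representation whose tensor square covers.

These results rest on a general positivity theorem. Write $f^\lambda$ for the dimension of $\lambda$ and $\chi^\lambda$ for its character. Let $g(\lambda^1,\dots,\lambda^k)$ be the multiplicity of the trivial representation in $\lambda^1\otimes\dots\otimes\lambda^k$. For $k=3$ this is the Kronecker coefficient. Let $|\sigma|$ be $n$ minus the number of cycles of $\sigma\in S_n$.

**Theorem 1.5.** Let $K=40000$, let $\lambda^1,\dots,\lambda^k\vdash n$, and put
$$r=\frac{n^{k-1}}{K^k\,M(\lambda^1)\cdots M(\lambda^k)}.$$
If $r\ge1$, then $g(\lambda^1,\dots,\lambda^k)>0$. If $r\geq2$, then
$$g(\lambda^1,\dots,\lambda^k)=\frac{f^{\lambda^1}\cdots f^{\lambda^k}}{n!}\,e^{E},\qquad E=e_1+e_2-\tfrac12e_1^2+O(n/r^3)=O(n/r),$$
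where $e_j=\sum_{|\sigma|=j}\prod_i\chi^{\lambda^i}(\sigma)/f^{\lambda^i}$.

Thus $g(\lambda,\mu,\nu)>0$ whenever $M(\lambda)M(\mu)M(\nu)\le K^{-3}n^2$. The theorem gives an asymptotic formula whenever this product is $o(n^{5/3})$. Slonim [Slo1] recently obtained such formulas, by a different method, for triples of nearly maximal dimension, for three staircases and for three squares.

**Corollary 1.6.** If $M(\lambda^1)\cdots M(\lambda^k)\le K^{-k-1}n^{k-1}$, then $\lambda^1\otimes\dots\otimes\lambda^k$ covers. In particular, take three uniform or Plancherel random partitions of $n$, arbitrarily coupled. With probability tending to $1$, their Kronecker coefficient is positive and their tensor product covers.

This answers Sellke's question [Sel] whether almost all Kronecker coefficients are positive. For Plancherel measure that also follows from [Slo1].

*Remark.* Our proofs do not use [OAI1, OAI2]. They do not reach small $n$, and they do not settle the chopped square or the Bessenrodt–Panova conjecture; see Section 7.

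## 2 Basic Tools

### 2.1 Partitions and Representations

Following [LS], let $c(\lambda,\mu,\nu)$ be the statement $g(\lambda,\mu,\nu)>0$. It is symmetric in its arguments and is unchanged when two of them are conjugated. For $\alpha\vdash m$ we have $c(\alpha,\alpha,(m))$ and $c(\alpha,\alpha',(1^m))$. For standard facts on symmetric functions we refer to [Mac].

We use two bounds from [BR]. A constituent of $\lambda\otimes\mu$ has at most $\lambda_1'\mu_1'$ rows. If $\lambda$ has Durfee size $D$, then a constituent of $\lambda^{\otimes2}$ has Durfee size at most $2D^2$.

A partition $\alpha$ has at most $b(\alpha)/k$ columns of height $k$, so
$$M(\alpha)\le(1+\log|\alpha|)\,b(\alpha).\tag{2.1}$$

**Definition 2.** A partition is *almost symmetric* if it is self-conjugate, or is obtained from a self-conjugate partition by adding one box to the first row.

Let $\mu\vdash m$ be almost symmetric. Then $b(\mu')\le b(\mu)+1$. Comparing rows with columns shows that
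$$\mu_1+\dots+\mu_i\le\frac{m+i^2}2+1\quad\text{for all }i,\qquad \mu_1+\dots+\mu_i\ge\frac m2\quad\text{for }i\ge\sqrt m.\tag{2.2}$$

### 2.2 The Semigroup Property and Dominance Ordering

The horizontal sum $\lambda+_H\mu$ has the columns of $\lambda$ and $\mu$ as its columns. The vertical sum $\lambda+_V\mu$ has their rows as its rows.

**Theorem 2.1 (Semigroup property [CHM]; vertical form in [LS]).** If $c(\lambda,\mu,\nu)$ and $c(\alpha,\beta,\theta)$, then
$$c(\lambda+_H\alpha,\ \mu+_H\beta,\ \nu+_H\theta)\quad\text{and}\quad c(\lambda+_V\alpha,\ \mu+_V\beta,\ \nu+_H\theta).$$

We need a refinement that records the support of a highest weight vector. Let $E,F,G$ be vector spaces of large dimension. Regard $\operatorname{Sym}(E\otimes F\otimes G)$ as the polynomial ring in variables $x_{ijs}$. Let $A_\alpha$ be the space of highest weight vectors of weight $(\alpha,\alpha)$ for $GL(E)\times GL(F)$. Then $A_\alpha A_\beta\subseteq A_{\alpha+_H\beta}$. The irreducible $GL(G)$-module $V_\nu$ occurs in $A_\alpha$ with multiplicity $g(\alpha,\alpha,\nu)$.

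**Definition 3.** Let $\pi_k$ be the ring homomorphism that sets $x_{ijs}=0$ whenever $i+j>k+1$. Let $c_k(\alpha,\nu)$ be the statement that $V_\nu$ occurs in $\pi_k(A_\alpha)$.

**Lemma 2.2.**

(a) $c_k(\alpha,\nu)$ implies $c_{k+1}(\alpha,\nu)$ and $c(\alpha,\alpha,\nu)$. Conversely, $c(\alpha,\alpha,\nu)$ implies $c_k(\alpha,\nu)$ when $k\ge2\alpha_1'$.

(b) $c_k(\alpha,\nu)$ and $c_k(\beta,\theta)$ imply $c_k(\alpha+_H\beta,\nu+_H\theta)$.

(c) If $c_{k-1}(\alpha,\theta)$ and $\nu/\theta$ is a horizontal strip of size $km$, then $c_k(\alpha+_H(m^k),\nu)$.

*Proof.* For (a), the maps $\pi_k$ are $GL(G)$-equivariant and $\pi_k=\pi_k\pi_{k+1}$. Also $A_\alpha$ involves only variables with $i,j\le\alpha_1'$. For (b), multiply highest weight vectors for $GL(G)$.

For (c), choose a copy $U\subseteq A_\alpha$ of $V_\theta$ on which $\pi_{k-1}$ is injective. As $\xi$ varies, the polynomials
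$$\Big(\det\big(\textstyle\sum_s\xi_sx_{ijs}\big)_{i,j\le k}\Big)^m$$
span a copy $U'\subseteq A_{(m^k)}$ of $V_{(km)}$. Under $\pi_k$ the determinant becomes, up to sign, the product of its antidiagonal entries. So $\pi_k$ is injective on $U'$, and $\pi_k(U')$ involves only the variables with $i+j=k+1$.

For $u\in U$ and $u'\in U'$, the part of $\pi_k(uu')$ of degree $km$ in these variables is $\pi_{k-1}(u)\,\pi_k(u')$. The two factors use disjoint variables. Hence $U\otimes U'$ embeds in $\pi_k(A_{\alpha+_H(m^k)})$, and Pieri's rule gives the result. ∎

Part (c) is modelled on the one-row induction step of [OAI1]. The next lemma extends the dominance theorems of Ikenmeyer [Ike] and of [LS, Appendix B].

**Lemma 2.3.** Let $\tau$ be a nonempty partition.

(a) Suppose that $c_L(\gamma,\theta)$ and that all columns of $\tau$ are taller than $L$. If $\nu/\theta$ has $|\tau|$ boxes, with at most $|\tau|/b(\tau)$ in each column, then $c(\gamma+_H\tau,\gamma+_H\tau,\nu)$.

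(b) If $|\nu|=|\tau|$ and $\nu_1'\le|\tau|/b(\tau)$, then $c(\tau,\tau,\nu)$.

(c) If $|\nu|=|\tau|$ and all rows of $\nu$ but the last have length at least $b(\tau)$, then $c_k(\tau,\nu)$ for $k\ge\tau_1'$.

*Proof.* Let $\kappa$ list the sizes of the blocks of $\tau$. A partition $\pi\vdash|\tau|$ dominates $\kappa$ if $\pi_1+\dots+\pi_i\ge\min(ib(\tau),|\tau|)$ for all $i$. This holds when $\pi_1'\le|\tau|/b(\tau)$, and it holds for the partition $\nu$ in (c).

In (a), the skew Schur function $s_{\nu/\theta}$ is nonzero in $\lfloor|\tau|/b(\tau)\rfloor$ variables. So it contains some $s_\pi$ with $\pi$ dominating $\kappa$. Therefore $\nu/\theta$ has a semistandard filling of content $\kappa$, for any ordering of the parts of $\kappa$. Now add the blocks of $\tau$ in order of increasing height, using Lemma 2.2(a),(c). Parts (b) and (c) follow in the same way, starting from $c_0(\varnothing,\varnothing)$. ∎

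## 3 Overview of the Analytic Approach

Up to normalization, $g(\lambda^1,\dots,\lambda^k)$ is the sum over $S_n$ of a product of normalized characters. This sum has a great deal of cancellation. Instead of estimating its terms, we view it as a value of a polynomial and locate the zeros of that polynomial.

**Definition 4.** For a class function $\phi$ on $S_n$ with $\phi(1)=1$, put
$$F_\phi(p_2,\dots,p_n)=\sum_{\sigma\in S_n}\phi(\sigma)\prod_{\ell\ge2}p_\ell^{m_\ell(\sigma)},$$
where $m_\ell(\sigma)$ is the number of $\ell$-cycles of $\sigma$. We say that $\phi$ *has radius* $r$ if $F_\phi\ne0$ whenever $|p_\ell|\le r^{\ell-1}$ for all $\ell$.

**Proposition 3.1.** The normalized character $\chi^\lambda/f^\lambda$ has radius $1/(600M(\lambda))$.

**Proposition 3.2.** If $\phi$ and $\psi$ have radii $r$ and $s$, then $\phi\psi$ has radius $nrs/64$.

Both propositions are proved in Section 4. We first deduce the positivity results.

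*Proof of Theorem 1.5.* Since $64\cdot600<K$, the function $\phi=\prod_i\chi^{\lambda^i}/f^{\lambda^i}$ has radius $r$. Setting $p_\ell=z^{\ell-1}$ shows that
$$P(z)=\sum_\sigma\phi(\sigma)z^{|\sigma|}=1+e_1z+e_2z^2+\cdots$$
has no zeros with $|z|\le r$. We have $P(1)=n!\,g(\lambda^1,\dots,\lambda^k)/\prod_if^{\lambda^i}$, which proves positivity when $r\ge1$.

Write $P(z)=\prod_\zeta(1-z/\zeta)$. There are fewer than $n$ factors, so the coefficient of $z^j$ in $\log P$ has modulus at most $nr^{-j}$. The first two coefficients are $e_1$ and $e_2-e_1^2/2$. Summing at $z=1$ gives the formula. ∎

*Proof of Corollary 1.6.* Apply Theorem 1.5 to $\lambda^1,\dots,\lambda^k,\nu$, using $M(\nu)\le n$. With probability tending to $1$, a uniform or Plancherel random partition has $M(\lambda)=O(\sqrt n\log n)$ [EL, VK]. ∎

*Remark.* The positivity bound is optimal up to the constant. Let $n=d^3$, let $\lambda=\mu$ have $d$ rows of length $d^2$, and let $\nu$ have $d^2+1$ rows of length at most $d$. Then $g(\lambda,\mu,\nu)=0$, while $M(\lambda)M(\mu)M(\nu)\le2n^2$.

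## 4 Proofs of Analytic Results

We write $(k)_j=k(k-1)\cdots(k-j+1)$.

### 4.1 A Zero-Free Region for Schur Functions

We write the Schur function as a Wronskian and factor it by Darboux–Crum transformations [Cru]. We then bound the factors by the method of majorants.

*Proof of Proposition 3.1.* Put $M=M(\lambda)$ and $R=8M$. Fix $p_\ell$ with $|p_\ell|\le(600M)^{1-\ell}$, and let $p_\ell=0$ for $\ell>n$. Set
$$F(w)=F_{\chi^\lambda/f^\lambda}(p_2w^2,p_3w^3,\dots),\qquad Z_k(w)=\sum_{\sigma\in S_k}\prod_{\ell\ge2}(p_\ell w^\ell)^{m_\ell(\sigma)},\qquad\vartheta=w\frac d{dw}.$$
We must show that $F(1)\neq0$.

**Step 1: a norm.** Let $\mathcal A$ be the algebra of complex functions on $\{0,\dots,2M\}$. Each $f\in\mathcal A$ is uniquely $f(k)=\sum_{j\le2M}a_j(k)_j$. Put
$$\|f\|=\sum_j|a_j|\,(R)_j.$$
Then $|f(k)|\le\|f\|$. A product $(k)_i(k)_j$ is a nonnegative combination of falling factorials. Evaluating this identity at $k=R$ shows that the norm is submultiplicative.

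The operator $(Tf)(k)=kf(k-1)$ sends $(k)_j$ to $(k)_{j+1}$, so $\|T\|\le R$. For $\beta\in\{0,\dots,2M\}$, define a linear operator $D_\beta$ by
$$D_\beta(k)_j=\sum_{i<j}(k)_i\prod_{i<m<j}(\beta-m).$$
Telescoping gives $(D_\beta f)(k)=(f(k)-f(\beta))/(k-\beta)$ for $k\ne\beta$. Since $|\beta-m|\le2M$ and $(R)_i\le(R)_j(6M)^{i-j}$, we have
$$\|D_\beta\|\le\frac1{6M}\sum_{s\ge0}3^{-s}=\frac1{4M}.$$
For a formal series $V=\sum V_mw^m\in\mathcal A[[w]]$, put $\|V\|_\rho=\sum\|V_m\|\rho^m$.

**Step 2: one row.** Regard $k\mapsto Z_k$ as an element $Z^{(0)}$ of $\mathcal A[[w]]$, and let $V^{(0)}=\vartheta Z^{(0)}/Z^{(0)}$. We claim that
$$\|V^{(0)}\|_2\le2M.\tag{4.1}$$
Put $Q(k)=Z_k/Z_{k+1}$ and $P_\ell(k)=(k)_\ell Z_{k-\ell}/Z_k$, the latter being $0$ for $k<\ell$. Then $P_0=1$ and
$$P_\ell=T(QP_{\ell-1}),\qquad Q^{-1}=1+\sum_{\ell\ge2}p_\ell w^\ell P_{\ell-1},\qquad V^{(0)}=\sum_{\ell\ge2}p_\ell w^\ell P_\ell.$$
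The second identity sorts $S_{k+1}$ by the cycle containing $k+1$. The third counts permutations with a marked non-fixed point. Let
$$\eta=\sum_{\ell\geq2}|p_\ell|\,2^\ell(2R)^{\ell-1}\le2\sum_{j\ge1}(32/600)^j<\tfrac18.$$

Suppose that the truncation of $Q$ at order $m$ has $\|\cdot\|_2$-norm at most $2$. Then the truncation of $P_\ell$ at order $m$ has norm at most $(2R)^\ell$. So the truncation of $Q^{-1}-1$ at order $m+1$ has norm at most $\eta$, and that of $Q$ has norm at most $2$. By induction $\|Q\|_2\le2$. Hence $\|V^{(0)}\|_2\le2R\eta\le2M$.

**Step 3: factoring the Wronskian.** Let $q=\lambda_1'\le M$ and $\beta_i=\lambda_i+q-i$. These are distinct elements of $\{0,\dots,2M\}$. Specialize the power sums to $x,p_2,p_3,\dots$ with $x=1/w$. Then
$$k!\,h_k=x^kZ_k,\qquad n!\,s_\lambda=f^\lambda x^nF,\qquad\frac{dh_k}{dx}=h_{k-1}.$$
By the Jacobi–Trudi identity, $s_\lambda$ is up to sign the Wronskian in $x$ of $h_{\beta_1},\dots,h_{\beta_q}$. Passing to the derivation $\partial=x\,d/dx=-\vartheta$ multiplies a Wronskian by $x^{\binom q2}$. Therefore
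$$\operatorname{Wr}_\partial\big(x^{\beta_1}Z_{\beta_1},\dots,x^{\beta_q}Z_{\beta_q}\big)=\text{const}\cdot x^{\beta_1+\dots+\beta_q}F(w),$$
with a nonzero constant.

Define recursively
$$Z^{(j)}=Z^{(j-1)}\big(1-D_{\beta_j}V^{(j-1)}\big),\qquad V^{(j)}=\vartheta Z^{(j)}/Z^{(j)}.$$
Each $Z^{(j)}$ has constant term $1$. If $\Phi_k=x^kZ^{(j-1)}(k)$, then $\partial\Phi_k=(k-V^{(j-1)}(k))\Phi_k$. So for $k\neq\beta_j$,
$$\partial\Phi_k-\Phi_k\frac{\partial\Phi_{\beta_j}}{\Phi_{\beta_j}}=(k-\beta_j)\,x^kZ^{(j)}(k).$$
Apply repeatedly the identity
$$\operatorname{Wr}(y_1,\dots,y_q)=y_1\operatorname{Wr}\big(\partial y_i-y_i\,\partial y_1/y_1\big)_{i\geq2}$$
and compare constant terms. This gives $F=\prod_{j=1}^qZ^{(j-1)}(\beta_j)$, and hence
$$\frac{\vartheta F}{F}=\sum_{j=1}^qV^{(j-1)}(\beta_j).\tag{4.2}$$

**Step 4: majorants.** With $V=V^{(j-1)}$ and $D=D_{\beta_j}$, we have
$$V^{(j)}=V-\frac{D\vartheta V}{1-DV}.$$
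If $\|V\|_\rho\le2M$, then $\|DV\|_\rho\le\frac12$, and so
$$\|V^{(j)}\|_\rho\le\sum_m\Big(1+\frac m{2M}\Big)\|V_m\|\rho^m\le\|V\|_{\rho e^{1/(2M)}}.$$
By (4.1) and induction, $\|V^{(j)}\|_\rho\le2M$ for $\rho=2e^{-j/(2M)}$. For $j\le M$ this radius exceeds $1$. Thus (4.2) converges on a disc of radius greater than $1$. The polynomial $F$ therefore has no zero in that disc. ∎

### 4.2 Products of Class Functions

We use the Schur–Szegő composition theorem in several variables (see [Hin]), and recall its short proof. For multi-indices, $\binom dm$, $(d)_m$, $m!$ and $x^m$ denote products over the coordinates.

**Lemma 4.1.** Suppose that $\sum\binom dma_mx^m$ and $\sum\binom dmb_mx^m$ have no zeros in the closed polydiscs of radii $(r_\ell)$ and $(s_\ell)$, respectively. Then their *composition* $\sum\binom dma_mb_mx^m$ has no zeros in the closed polydisc of radii $(r_\ell s_\ell)$.

*Proof.* Scale all radii to $1$. Replace each $\binom{d_\ell}{m_\ell}x_\ell^{m_\ell}$ by the elementary symmetric polynomial of degree $m_\ell$ in $d_\ell$ new variables. By the Grace–Walsh–Szegő theorem [RS], both polynomials remain zero-free on the closed unit polydisc. Multiply them, using disjoint sets of variables.

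If $A+Bx+Cy+Dxy\ne0$ for $|x|,|y|\le1$, then setting $x=y$ shows that $|D|<|A|$. So $A+Dz\ne0$ for $|z|\le1$. Apply this contraction, due to Asano, to each pair of corresponding variables. Then set the variables in each group equal. ∎

We compose with two fixed polynomials. The first is $\sum_m\binom dm(d)_mx^m$, which counts the matchings of $K_{d,d}$. By the Heilmann–Lieb theorem [HL], it has no zeros with $|x|\le1/(4d)$.

The second is
$$E_n(w)=\sum_{j\le n}\frac{w^j}{j!}=\sum_j\binom nj\frac{w^j}{(n)_j}.$$
It has no zeros with $|w|\le n/4$, because there
$$|1-e^{-w}E_n(w)|=\Big|\int_0^we^{-t}\frac{t^n}{n!}\,dt\Big|\le e^{n/4}\frac{(n/4)^{n+1}}{(n+1)!}\le\Big(\frac{e^{5/4}}4\Big)^{n+1}<1.$$

*Proof of Proposition 3.2.* Index cycle types by $m=(m_2,\dots,m_n)$. Put $|m|=\sum\ell m_\ell$, $t_\ell=p_\ell/\ell$ and $d_\ell=\lfloor n/\ell\rfloor$. Counting permutations of each type gives
$$F_\phi=\sum_m\phi(m)\,(n)_{|m|}\frac{t^m}{m!}=\sum_m\binom dm\frac{\phi(m)\,(n)_{|m|}}{(d)_m}\,t^m.$$
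Compose $F_\phi$ with $F_\psi$ in the variables $t$. Then compose the result with $\sum_m\binom dm(d)_mt^m$. We find that
$$H(t)=\sum_m\phi(m)\psi(m)\,(n)_{|m|}^2\frac{t^m}{m!}$$
has no zeros with $|t_\ell|\le(rs)^{\ell-1}/(4\ell^2d_\ell)$. In particular it has none with $|p_\ell|\le(rs)^{\ell-1}/(4n)$.

Fix such a point $p$. The polynomial $w\mapsto H(t_2w^2,t_3w^3,\dots)$ has degree at most $n$ and no zeros with $|w|\le1$. Composing it with $E_n$ divides the coefficient of $w^j$ by $(n)_j$. The result is $F_{\phi\psi}(p_2w^2,p_3w^3,\dots)$, which is therefore nonzero at $w=n/4$. So $F_{\phi\psi}$ has no zeros with $|p_\ell|\le\frac1{16}(nrs/4)^{\ell-1}$. This polydisc contains the one required. ∎

## 5 Overview of the Combinatorial Approach

Our results on tensor squares follow from one statement, proved in Section 6.

**Theorem 5.1.** There is an absolute constant $C$ such that the following holds for large $n$. If $\lambda\vdash n$ is almost symmetric and $b(\lambda)\le n^{3/4}/(\log n)^C$, then for every $\nu\vdash n$ we have $c(\lambda,\lambda,\nu)$ or $c(\lambda,\lambda,\nu')$.

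Theorem 1.5 already handles those $\nu$ whose rows and columns are not much longer than $\sqrt n$. The difficulty is that $\nu$ may have a long arm or leg. As in [LS], we cut all three diagrams into pieces and reassemble them with the semigroup property.

We sort the columns of the arm and the rows of the leg into classes of comparable length. All classes but one are then mostly removed, by deleting symmetric strips from $\lambda$. If the last class is not dominant, it is removed too and Theorem 1.5 applies. If it is dominant, we either cut $\lambda$ into many pieces of small height, or build the rest of $\nu$ approximately and correct the error with Lemma 2.3(a).

*Proof of Theorem 1.2.* If $\lambda=\lambda'$, the two alternatives in Theorem 5.1 are equivalent. This gives the first claim.

For the second, let $\lambda$ be self-conjugate of Durfee size $D$, with $\lambda_i=i+5D^2(D+1-i)$ for $i\le D$. Then $n=5D^4+5D^3+D$. The first $D$ columns have distinct heights. Every other block has at most $5D^2$ columns, of height at most $D$. So $b(\lambda)=5D^3+1\le2n^{3/4}$. Since $n\ge(2D^2+1)^2$, some $\nu\vdash n$ has Durfee size greater than $2D^2$. This $\nu$ does not occur in $\lambda^{\otimes2}$. ∎

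*Proof of Corollary 1.3.* We have $|\gamma_m|=3m^2$ and $b(\gamma_m)=3m-1$, which settles the carets.

The number of self-conjugate partitions of $n$ is $\Theta(n^{-3/4}e^{\pi\sqrt{n/6}})$ [Hag]. Suppose that one of them, $\lambda$, has a block with more than $n^{2/3}$ boxes. Delete the columns of this block and the rows with the same indices. What remains is self-conjugate, of size less than $n-n^{2/3}$. It determines $\lambda$ once the position, height and width of the block are given. So the proportion of such $\lambda$ is at most $n^{O(1)}e^{-\Omega(n^{1/6})}$. Theorem 1.2 applies to all the others. ∎

*Proof of Theorem 1.4.* By the previous proof, some self-conjugate partition of $n-1$ has all blocks of size at most $n^{2/3}$. Add a box to its first row to obtain $\lambda$. Since $\lambda\ne\lambda'$, its restriction to $A_n$ is irreducible. Every irreducible representation of $A_n$ occurs in the restriction of some $\nu$, and $\nu$ and $\nu'$ have the same restriction. Now apply Theorem 5.1. ∎

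## 6 Detailed Proof of Theorem 5.1

### 6.1 Parameters and Classes

Let $C_0$ be a large integer constant, and put
$$u=\lceil\log n\rceil,\quad\Lambda=u^{C_0},\quad N=\lceil\sqrt n\rceil,\quad a=n^{1/4},\quad W=N\Lambda,\quad d=a\Lambda^3.$$
We take $C=3C_0+1$, so that $b(\lambda)\le n/d$.

Write $x\lesssim y$ if $x\le u^Ay$ for an absolute constant $A$ that does not depend on $C_0$. We choose $C_0$ much larger than all such exponents below, and then take $n$ large. For example, $x\lesssim n/\sqrt\Lambda$ implies $x=o(n/u^2)$.

**Lemma 6.1.** If $|\alpha|=|\theta|$, $M(\alpha)\lesssim|\alpha|/(a\Lambda)$ and $M(\theta)\lesssim W$, then $c(\alpha,\alpha,\theta)$.

*Proof.* We have $M(\alpha)^2M(\theta)\lesssim|\alpha|^2/\Lambda$, so Theorem 1.5 applies. ∎

The semigroup property needs pieces of exactly equal size. We arrange this with the following lemma, proved in Appendix A.

**Lemma 6.2.** Let $\mathcal C$ be a multiset of at least $W/3$ positive integers, each at most $h\le N$, with sum $|\mathcal C|$. There is a positive integer $v\lesssim h$ such that every multiple of $v$ in $[0,|\mathcal C|-vh]$ is the sum of a submultiset.

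We also use two zero-sum facts.

- Among any $v$ integers, some nonempty subcollection has sum divisible by $v$. So deleting fewer than $v$ terms from a list makes its sum divisible by $v$.
- Among any $2v-1$ integers, some $v$ have sum divisible by $v$ [EGZ]. So deleting fewer than $2v$ terms makes both the sum and the number of terms divisible by $v$.

**Definition 5.** Let $|\nu|\le n$. The *arm* of $\nu$ consists of its columns of index greater than $N$. The *leg* consists of its rows of index greater than $N$. The remaining boxes form the *corner*.

For $h$ a power of $2$, the arm columns with height in $(h/2,h]$ form a *class of scale* $h$, and so do the leg rows with length in $(h/2,h]$. A class is *large* if it has at least $W$ members.

There are at most $2u$ nonempty classes, and they are pairwise disjoint. Deleting members of one class changes neither the corner nor any other class. A large class has $h\le2n/W\le2N/\Lambda$.

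### 6.2 Removing Symmetric Strips

Index the rows and columns of the self-conjugate partition underlying $\lambda$ by $1,\dots,\lambda_1'$. For a set $T$ of indices containing $1$, let $\lambda[T]$ be obtained by deleting the rows and columns whose indices are not in $T$. The extra box, if any, is kept. So $\lambda[T]$ is almost symmetric.

Let $I$ be the set of indices $i$ with $i\le N/u^3$ or $i\equiv1\pmod{u^3}$. Suppose that $T\supseteq I$ and $\mu=\lambda[T]$. Two columns whose heights in $\lambda$ differ by at least $u^3$ have different heights in $\mu$. Hence $b(\mu)\le u^3b(\lambda)$, and by (2.1),
$$b(\mu),\ b(\mu'),\ M(\mu)\ \lesssim\ n/d.\tag{6.1}$$

**Lemma 6.3.** Let $T\supseteq I$ and $\mu=\lambda[T]$, with $m=|\mu|\ge n/u^2$. Let $\nu\vdash m$ have a large class. Then there are $\tilde T$ with $I\subseteq\tilde T\subsetneq T$, and $\tilde\nu$ obtained by deleting members of this class, such that $\tilde\mu=\lambda[\tilde T]$ has size $|\tilde\nu|$ and
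$$c(\tilde\mu,\tilde\mu,\tilde\nu)\implies c(\mu,\mu,\nu).$$

*Proof.* Let $h$ be the scale of the class, so that $hW\le2m$. Pair off members of equal length. This gives two disjoint copies of one multiset with at least $W/3$ elements and sum at least $hW/6$. Let $v$ be given by Lemma 6.2 for this multiset.

**Choosing the strips.** The number of boxes with both indices in $I$ is at most $N^2/u^6+2(n/u^3+M(\lambda))=o(m)$. By symmetry, the columns of $\mu$ indexed by $T\setminus I$ contain at least $(\frac12-o(1))m$ boxes. Each has height at most $u^3N$.

Call $i$ *diagonal* if $(i,i)\in\lambda$. Let $Y$ consist of either all diagonal or all non-diagonal indices in $T\setminus I$, chosen so that its columns contain $y\ge m/5$ boxes. Put
$$q=\lceil20y/(hW)\rceil\ge2.$$
Let $S$ consist of the $q$th, $2q$th, … elements of $Y$. These columns contain between $y/q-u^3N$ and $y/q$ boxes. Delete fewer than $2v$ elements of $S$, so that $v$ divides both $|S|$ and this number of boxes. The deletion loses $\lesssim hN$ boxes.

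Let $\alpha$ consist of the columns of $\mu$ indexed by $S$. Then
$$\frac{hW}{50}\le|\alpha|\le\frac{hW}{20},\qquad b(\alpha)\le\frac{b(\mu)}q+u^3N\lesssim\frac{hW}d+N.$$

Put $\tilde T=T\setminus S$. Let $\beta$ consist of the rows indexed by $S$, with the columns indexed by $S$ removed. If $Y$ is non-diagonal, then $\beta'=\alpha$. Otherwise $\beta'$ is obtained by shortening every column of $\alpha$ by $|S|$, and these columns have height at least $|Y|\ge2|S|$. In both cases $v$ divides $|\beta|$, $|\alpha|/2\le|\beta|\le|\alpha|$, and $b(\beta')\le b(\alpha)$. Since $1\notin S$,
$$\mu=(\tilde\mu+_V\beta)+_H\alpha,\qquad\mu'=(\tilde\mu'+_V\beta)+_H\alpha.\tag{6.2}$$

**Matching the strips.** By Lemma 6.2, there are disjoint sets of members of the class with total sizes $|\alpha|$ and $|\beta|$. Let $\theta^1$ and $\theta^2$ be the partitions having these members as columns. Each has at most $h$ rows and at most $W$ columns.

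For $\zeta\in\{\alpha,\beta'\}$ we have
$$|\zeta|/b(\zeta)\gtrsim\min(d,h\Lambda).$$
If $h\le a$, this ratio is at least $h$, and Lemma 2.3(b) applies. If $h>a$, then (2.1) gives $M(\zeta)\lesssim|\zeta|/(a\Lambda)$, and Lemma 6.1 applies. Either way, we obtain $c(\alpha,\alpha,\theta^1)$ and $c(\beta,\beta,\theta^2)$.

Let $\tilde\nu$ be $\nu$ with the chosen members deleted. If the class is in the arm, then $\nu=\tilde\nu+_H\theta^2+_H\theta^1$, and the lemma follows from (6.2) and Theorem 2.1. If it is in the leg, then $\nu'=\tilde\nu'+_H\theta^2+_H\theta^1$. The same argument then takes $c(\tilde\mu,\tilde\mu',\tilde\nu')$ to $c(\mu,\mu',\nu')$, which is equivalent to the claim. ∎

### 6.3 Diagrams of Small Height

**Lemma 6.4.** Suppose that $n\lesssim|\alpha|\le n$, $b(\alpha)\lesssim n/d$ and $\alpha_1'\lesssim N$. Let $\theta=\theta^0+_H\mathcal D$ have size $|\alpha|$, with $M(\theta^0)\lesssim W$ and $|\theta^0|\le|\alpha|/2$. Suppose that the columns of $\mathcal D$ have heights in $(h/2,h]$, where $h\le N$. If $h>a$ or $|\theta^0|\ge aW$, then $c(\alpha,\alpha,\theta)$.

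*Proof.* Let $N'=\max(N,\alpha_1')$. Deal the columns of $\alpha$ cyclically, in decreasing order, into $\lfloor|\alpha|/(2N')\rfloor$ *bundles*. The sizes of two bundles differ by at most $N'$, so each size lies in $[N',4N']$. By (2.1), each bundle has $\lesssim N/d$ columns.

A union $\zeta$ of bundles with $|\zeta|\ge aW/5$ therefore has
$$M(\zeta)\lesssim|\zeta|/d+N\lesssim|\zeta|/(a\Lambda).$$
Call such a union *good*. By Lemma 6.1, the square of a good union contains every partition of the same size with $M\lesssim W$.

Suppose that $h>a$. While $\mathcal D$ has at least $2W$ columns, take $W$ of them and obtain $v$ from Lemma 6.2. Choose unused bundles of total size between $hW/4$ and $hW/3$. Put back fewer than $v$ of them, so that the total is divisible by $v$. The chosen bundles form a good union, and its size is the total size of some of the $W$ columns. Remove both, using Theorem 2.1.

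When this process stops, the rest of $\theta$ has $M\lesssim W$. The unused bundles either form all of $\alpha$ or have size at least $aW/2$. So they form a good union, and we are done.

Now suppose that $h\le a$ and $|\theta^0|\ge aW$. Then $\mathcal D$ has at least $W$ columns, so Lemma 6.2 gives $v$ for $\mathcal D$. Choose bundles of total size at most $|\mathcal D|-vh$ and within $4N'$ of it. Put back fewer than $v$ of them to make the total divisible by $v$.

The resulting union $\zeta$ has $|\zeta|\gtrsim n$, so $|\zeta|/b(\zeta)\gtrsim d$. By Lemma 2.3(b), its square contains a union of columns of $\mathcal D$ of the same size. The rest of $\mathcal D$ has $\lesssim hN$ boxes, hence $\lesssim N$ columns. The unused bundles have size at least $|\theta^0|$, so they form a good union. Theorem 2.1 finishes the proof. ∎

### 6.4 Completing the Proof

If $\nu$ has no arm or leg, Lemma 6.1 applies. Otherwise let $\mathcal C$ be a class with the most boxes, and let $h$ be its scale. Replacing $\nu$ by $\nu'$ if necessary, assume that $\mathcal C$ is in the arm. We prove $c(\lambda,\lambda,\nu)$.

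The corner and $\mathcal C$ together have at least $n/(2u)$ boxes. So we may apply Lemma 6.3 repeatedly until no class other than $\mathcal C$ is large. It remains to prove $c(\mu,\mu,\nu)$ for the reduced partitions. Here $\mu$ is almost symmetric and satisfies (6.1), and
$$m=|\mu|\ge\frac n{2u},\qquad\nu=\nu^0+_H\mathcal C,\qquad M(\nu^0)\le N+2uW\lesssim W.$$
Put $t=|\nu^0|$.

If $\mathcal C$ is not large, Lemma 6.1 applies. If $t\ge n/u^2$, we may continue with Lemma 6.3 until $\mathcal C$ is not large, and then apply Lemma 6.1. So assume that $\mathcal C$ is large and $t<n/u^2$. In particular $t=o(m)$ and $h\le2N/\Lambda$.

**Case 1: $h>a$ or $t\ge aW$.** Let $v$ be given by Lemma 6.2 for $\mathcal C$. Let $k_1<k_2<\cdots$ be the distinct column heights of $\mu$. There are at most $\sqrt{2n}$ of them. Mark the rows of $\mu$ whose index is

- at most $N/u$, or
- a multiple of $4$ not exceeding $N$, or
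- one of $k_4,k_8,\dots$.

By (2.2), the second family has at least $(\frac18-o(1))m$ boxes. Also by (2.2), the rows of index greater than $N/u$ have at least $(\frac12-o(1))m$ boxes. Each of these rows has length at most $uN$. The second and third families each take at most a quarter of their boxes, up to an error of $uN$. So the unmarked rows have at least $(\frac14-o(1))m$ boxes.

Mark fewer than $v$ further rows, so that the unmarked total is divisible by $v$. This moves $\lesssim hN$ boxes, which is $o(m)$. Write $\mu=\alpha+_V\beta$, where $\alpha$ consists of the marked rows. Then
$$|\alpha|\ge m/9,\qquad|\beta|\ge m/5,\qquad\alpha_1'\lesssim N,\qquad\beta_1\le uN,\qquad b(\beta')\le b(\mu').$$
The third family ensures that at most four blocks of $\mu$ merge into one block of $\alpha$. So $b(\alpha)\le4b(\mu)$.

By Lemma 6.2 we can write $\mathcal C=\mathcal D+_H\mathcal D_1$ with $|\mathcal D_1|=|\beta|$. We have $c(\beta',\beta',\mathcal D_1)$, by Lemma 2.3(b) if $h\le a$ and by Lemma 6.4 if $h>a$. Lemma 6.4 also gives $c(\alpha,\alpha,\nu^0+_H\mathcal D)$. Theorem 2.1 now gives $c(\mu,\mu,\nu)$.

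**Case 2: $h\le a$ and $t<aW$.** We construct a partition $\theta\subseteq\nu$ to which Lemma 2.3(a) applies.

*Approximating $\nu^0$.* For each column of $\nu^0$, of height $j$ say, take a square of side $\lfloor\sqrt j\rfloor$. (Squares are used in a similar way in [IP].) The largest side $s$ satisfies $s\lesssim a\sqrt\Lambda$. Put $w=\lceil a\Lambda^2\rceil$.

Place the squares in decreasing order on shelves of width $w$, opening a new shelf whenever the next square does not fit. The height of a shelf is the side of its first square. Every shelf but the last is filled to width more than $w-s$, by squares at least as tall as the next shelf. So if $x$ is the total height, the squares have area at least $(x-s)(w-s)$. Their area is at most $t$. Hence the height $x$ and the unused area $z$ satisfy
$$x\le s+2t/w\lesssim N/\Lambda,\qquad z\le s(x+w)\lesssim aN/\sqrt\Lambda.$$

The rectangle $Q=(w^x)$ is assembled from the squares and leftover rectangles by horizontal and vertical sums. Use the alternating representation for each square and the trivial representation for each leftover rectangle. Theorem 2.1 gives $c(Q,Q,\theta^1)$. Here $\theta^1$ has one column of height $\lfloor\sqrt j\rfloor^2\ge j-2s$ for each column of $\nu^0$ of height $j$, and $z$ further columns of height $1$.

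*Locating $Q$ in $\mu$.* Let $L$ be the largest integer such that the columns of $\mu$ taller than $L$ contain at least $m/10$ boxes. Let $\tau$ consist of those columns. Then $|\tau|\le m/10+b(\mu)$.

By (2.2), the columns of height at most $4x$ contain at most $(\frac12+o(1))m$ boxes. So those with height in $(4x,L]$ contain at least $m/3$. Each of these has at least an eighth of its boxes in rows $i$ with $x<i\le L/2$. These rows therefore have at least $m/(24b(\mu'))\gtrsim d$ distinct lengths. Whenever $\mu_i>\mu_{i+1}$, there is a column of height $i$. So $\mu$ has at least $w$ columns with heights in $(x,L/2]$.

Let $\gamma$ consist of $w$ such columns. Write
$$\gamma=Q+_V\xi^2,\qquad\mu=\gamma+_H\xi^3+_H\tau.$$
Both $\xi^2$ and $\xi^3$ have at most $L$ rows, and all their blocks have size at most $b(\mu)$.

*Filling the other pieces.* Choose three disjoint sets of columns of $\mathcal C$. The first has $z$ columns. The other two, $\mathcal C_2$ and $\mathcal C_3$, are minimal subject to $|\mathcal C_i|\ge|\xi^i|+hb(\mu)$. This is possible because $|\mathcal C|=m-o(m)$, while $|\xi^2|+|\xi^3|\le0.9m$ and $hz+hb(\mu)\lesssim n/\sqrt\Lambda$.

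For $i=2,3$, let $\theta^i$ consist of the first $|\xi^i|$ boxes of $\mathcal C_i$, read row by row from the top. At least $hb(\mu)$ boxes are left over, in at most $h$ rows. So all rows of $\theta^i$ but the last have length at least $b(\mu)$. Lemma 2.3(c) gives $c_L(\xi^i,\theta^i)$, which is trivial if $\xi^i$ is empty.

Theorem 2.1 gives $c(\gamma,\gamma,\theta^1+_H\theta^2)$. Since $\gamma_1'\le L/2$, Lemma 2.2(a),(b) yield
$$c_L(\gamma+_H\xi^3,\theta),\qquad\text{where }\theta=\theta^1+_H\theta^2+_H\theta^3.$$

*Correcting the error.* Pad $\theta$ with empty columns. By construction, its columns are then matched with those of $\nu$, and each is shorter than its partner by an amount in $[0,\max(2s,h)]$. This remains true after both lists are sorted. So $\theta\subseteq\nu$, and the columns of $\nu/\theta$ have $\lesssim a\sqrt\Lambda$ boxes each.

On the other hand, $|\nu/\theta|=|\tau|$ and $|\tau|/b(\tau)\gtrsim d=a\Lambda^3$. Lemma 2.3(a) gives $c(\mu,\mu,\nu)$. This completes the proof of Theorem 5.1. ∎

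## 7 Concluding Remarks

*Remark.* The thresholds on $n$ are effective, but far too large for the remaining cases to be checked by computer. We therefore prove the caret conjecture and the statement for $A_n$ only up to finitely many cases.

*Remark.* It would be more natural to assume a bound on $M(\lambda)$ than on $b(\lambda)$. We expect that $\lambda^{\otimes2}$ covers for every self-conjugate $\lambda$ with $M(\lambda)\le cn^{3/4}$ that is not a square. This would be a quantitative form of the Bessenrodt–Panova conjecture, and we have not proved it. The obstacle is Lemma 2.3, which gives little for a diagram with one very large block. For squares and chopped squares, Theorem 1.5 still supplies every $\nu$ with $M(\nu)\le n/(2K^3)$.

*Remark.* Three factors cannot be replaced by two in Corollary 1.6. Two independent random partitions are almost never equal, so their product almost never contains the trivial representation.

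## A Appendix: Technical Lemma on Subset Sums

The use of sunflowers here is due to Erdős and Sárközy [ES]. The sunflower lemma [ER] states that any family of more than $k!(p-1)^k$ sets of size $k$ contains $p$ sets whose pairwise intersections all coincide.

*Proof of Lemma 6.2.* Regard the $s\ge W/3$ elements of $\mathcal C$ as distinct objects. Put $k=\lceil\log_2n\rceil$ and $p=\lfloor s/(2k^2)\rfloor$, so that $p\ge N\ge h$.

There are at least $(s/k)^k$ subsets of size $k$, and their sums take at most $kh\le2^k$ values. So at least $(s/2k)^k>k!(p-1)^k$ of them have the same sum. Choose a sunflower of $p$ such sets and delete their common intersection. This leaves $p$ disjoint nonempty sets, the *petals*, all with the same sum $v\le kh$.

From the other elements, repeatedly extract a nonempty group of at most $v$ elements whose sum is divisible by $v$, until fewer than $v$ elements remain. Each group has sum at most $vh\le pv$. The groups and petals together have sum at least $|\mathcal C|-vh$.

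Given a multiple of $v$ in the stated range, take groups one at a time for as long as their total does not exceed it. The deficit is then a multiple of $v$ and is at most $pv$. Petals make it up exactly. ∎
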